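\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{On Network Decomposition with Small Messages and No Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Ghaffari and Kuhn [PODC 2019] showed that network decompositions can be computed in $\poly(\log n)$ rounds of the \CONGEST model with few random bits, or with a very small error probability. We show that no random bits and no error are needed, already within the $O(\log^2 n)$ rounds of the classic randomized algorithms.
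\begin{itemize}
\item We deterministically compute a decomposition with $O(\log n)$ colors, weak diameter $O(\log n)$ and congestion $1$ in $O(\log^2 n)$ rounds of \CONGEST. The fastest previous deterministic \CONGEST algorithm takes $\tO(\log^3 n)$ rounds and has a larger diameter. In the \LOCAL model we get strong diameter $O(\log n)$ in $O(\log^2 n)$ rounds, improving on $\tO(\log^2 n)$.
\item In \CONGEST, we get $O(\log n)$ colors and strong diameter $O(\log n)$ deterministically in $O(\log^3 n)$ rounds. This answers a question of Chang and Ghaffari [PODC 2021].
\item With $\poly(\log n)$ colors, we get weak diameter $O(\log n/\log\log n)$ deterministically in $O(\log^2 n/\log\log n)$ rounds of \CONGEST.
\end{itemize}
All of these results come from one process. It raises the head starts of cluster centers in $O(\log n)$ steps, and every node is clustered in most of the steps.
\end{abstract}

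\section{Introduction}

How much faster can a local graph problem be solved with randomness than without it? For locally checkable problems, the general answer goes through \emph{network decomposition}~\cite{AGLP89}: a partition of the network into clusters of small diameter, colored with few colors so that adjacent clusters differ. Any deterministic algorithm for this problem yields a way to derandomize algorithms for all locally checkable problems~\cite{GKM17,GHK18}. The benchmark is set by the randomized algorithms of Linial and Saks~\cite{LS93} and of Elkin and Neiman~\cite{EN16}. They achieve $O(\log n)$ colors and diameter $O(\log n)$ in $O(\log^2 n)$ rounds of the \CONGEST model, with error probability $1/\poly(n)$.

Ghaffari and Kuhn~\cite{GK19} moved from these algorithms toward deterministic ones in two directions. The first was to use less randomness: $\poly(\log n)$ shared bits give $O(\log n)$ colors and diameter $O(\log^2 n)$ in $\poly(\log n)$ rounds~\cite[Theorem 3.6]{GK19}. The second was to fail less often: for $t\geq\log^{c}n$ with a large constant $c$, one gets $t$ colors and diameter $t$ in $t$ rounds, with error probability $n^{-2^{\Omega(\log^2 t)}}$~\cite[Theorem 4.2]{GK19}. Both results hold in \CONGEST and produce decompositions with \emph{congestion $1$}. This means that each cluster comes with a tree of small diameter that contains it, and that the trees of one color are disjoint.

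Deterministic $\poly(\log n)$-round algorithms have been found since, but all of them are slower than the randomized benchmark. With small messages, the gap is more than a $\log n$ factor. In this paper we close this gap for decompositions with congestion $1$. We first summarize what is known.

\subsection{An Overview of the Developments on Deterministic Decompositions}

All decompositions in this overview have $O(\log n)$ colors. The notation $\tO(\cdot)$ hides $\poly(\log\log n)$ factors.

\paragraph{Polylogarithmic Time:} Rozho\v{n} and Ghaffari~\cite{RG20} gave the first deterministic $\poly(\log n)$-round algorithm, which settled the qualitative question behind~\cite{GK19}. It has weak diameter $O(\log^3 n)$ and takes $O(\log^8 n)$ rounds of \CONGEST. Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR21} improved this to weak diameter $O(\log^2 n)$ in $O(\log^5 n)$ rounds.

\paragraph{Strong Diameter with Small Messages:} Chang and Ghaffari~\cite{CG21} obtained strong diameter $O(\log^2 n)$ in $\poly(\log n)$ rounds of \CONGEST, and the time was later reduced to $O(\log^5 n)$~\cite{REGH22}. Chang and Ghaffari asked whether strong diameter $O(\log n)$ is possible deterministically in polylogarithmic time. They asked the same about \emph{ball carving} with strong diameter $O(\log n/\eps)$, where the task is to cover all but an $\eps$ fraction of the nodes by non-adjacent clusters.

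\paragraph{Derandomizing Head Starts:} The fastest known algorithms derandomize the clustering of Miller, Peng, and Xu~\cite{MPX13}. In \CONGEST, Ghaffari, Grunau, Haeupler, Ilchi, and Rozho\v{n}~\cite{GGHIR23} obtain strong diameter $O(\log n\cdot\log\log\log n)$ in $\tO(\log^3 n)$ rounds. In \LOCAL, Ghaffari and Grunau~\cite{GG24} obtain strong diameter $O(\log n)$ in $\tO(\log^2 n)$ rounds; see~\cite{CD26} for a recent extension with the same round complexity. To our knowledge, \cite{GGHIR23} and~\cite{GG24} are the state of the art, and they are the works closest to ours.

\subsection{Our Contribution}

We return to both directions of~\cite{GK19}. Table~\ref{tab:results} compares the resulting decompositions with earlier ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\hline
 & Model & Colors & Diameter & Rounds\\
\hline
\cite{EN16} (randomized) & \CONGEST & $O(\log n)$ & $O(\log n)$, strong & $O(\log^2 n)$\\
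\cite{GGHIR23} & \CONGEST & $O(\log n)$ & $O(\log n\log\log\log n)$, strong & $\tO(\log^3 n)$\\
\cite{GG24} & \LOCAL & $O(\log n)$ & $O(\log n)$, strong & $\tO(\log^2 n)$\\
\hline
Theorem~\ref{thm:main} & \CONGEST & $O(\log n)$ & $O(\log n)$, congestion $1$ & $O(\log^2 n)$\\
Theorem~\ref{thm:local} & \LOCAL & $O(\log n)$ & $O(\log n)$, strong & $O(\log^2 n)$\\
Theorem~\ref{thm:strong} & \CONGEST & $O(\log n)$ & $O(\log n)$, strong & $O(\log^3 n)$\\
Theorem~\ref{thm:faster} & \CONGEST & $O(\log^4 n)$ & $O\big(\frac{\log n}{\log\log n}\big)$, congestion $1$ & $O\big(\frac{\log^2 n}{\log\log n}\big)$\\[2pt]
\hline
\end{tabular}
\caption{Network decomposition algorithms. All but the first are deterministic.}
\label{tab:results}
\end{table}

\subsubsection{Direction 1 --- A short list of clusterings in place of a random one}

One phase of the algorithm of~\cite{EN16} samples non-adjacent clusters of radius $O(\log n)$ that cover each node with constant probability. In Theorem~\ref{thm:family} we replace this distribution by an explicit list. In $O(\log^2 n)$ rounds of \CONGEST, we deterministically compute $O(\log n)$ such clusterings so that \emph{every} node is covered by at least half of them. Sampling from the list takes only $\log\log n+O(1)$ shared bits. For comparison, \cite{GGHIR23} needs $\tO(\log^2 n)$ rounds for a single clustering that covers half of the nodes.

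\subsubsection{Direction 2 --- Round complexity at error probability zero}

Giving each node the index of the first clustering that covers it proves our main result, Theorem~\ref{thm:main}: \emph{a decomposition with $O(\log n)$ colors, diameter $O(\log n)$ and congestion $1$ can be computed deterministically in $O(\log^2 n)$ rounds of \CONGEST.} As a consequence, derandomizing a \LOCAL algorithm for a locally checkable problem costs a factor of only $O(\log^2 n)$ (Corollary~\ref{cor:derand}).

In \LOCAL, strong diameter comes at no extra cost (Theorem~\ref{thm:local}). In \CONGEST it costs us a factor of $\log n$, and Theorem~\ref{thm:strong} answers both questions of~\cite{CG21}. Finally, Theorem~\ref{thm:faster} gives a decomposition with $\poly(\log n)$ parameters in $o(\log^2 n)$ rounds.

\subsubsection{The method and its sources}

As in~\cite{MPX13,EN16}, each node $c$ has a head start $h(c)$, and a node $u$ is clustered if one $c$ maximizes $h(c)-d(u,c)$ by a clear margin. Suppose that in each step, every head start is raised with probability $1/2$. An unclustered node has at least two close competitors, and it gains when \emph{either} of them is raised. Its best value therefore grows at a higher rate than a single head start does. Over a long enough run of $\Theta(\log n)$ steps, even the largest head start grows at nearly the average rate. Since no node's best value exceeds the largest head start, no node can be unclustered in many steps.

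This argument only involves pairs of competitors, so derandomizing one step amounts to finding a large cut in a weighted graph. Moreover, each step produces a whole color class. The cut is found with a defective coloring of that graph. Computing the coloring anew in each step would cost an extra $\log^* n$ factor. We avoid this by using a smooth version of the maximum, under which the weights change slowly and most of the coloring work can be reused.

Several ingredients are known. Derandomizing head starts step by step, with a pairwise analysis and a potential function, is due to~\cite{GGHIR23}. Sharing work on head starts between colors, and redoing it on a dyadic schedule, is due to~\cite{GG24}; we use such a schedule for the defective colorings. Rounding through weighted defective colorings comes from~\cite{KS18,GK21,FGGKR23}, and the color reduction by polynomials from~\cite{Lin92,Kuh09}. We aggregate over overlapping trees as in~\cite{GGR21}, and our potential is a pessimistic estimator in the sense of~\cite{Rag88}. The new parts are the process in which every step yields a color, its potential function, and the amortization of the colorings.

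\section{Model and Preliminaries}

\paragraph{Communication Model:} The network is an undirected graph $G=(V,E)$ with hop distance $d(\cdot,\cdot)$. Nodes know an upper bound $n$ on $|V|$ and have distinct $O(\log n)$-bit identifiers. In each synchronous round, a node may send a message to each neighbor. Messages have $O(\log n)$ bits in \CONGEST and any length in \LOCAL. We write $\log$ for $\log_2$.

The parameters $r$ and $1/\eps$ below are at most polynomial in $n$. Replacing $n$ by a fixed power of itself does not affect our bounds. We may thus assume that identifiers lie in $\{0,\dots,n-1\}$, that $r,1/\eps\leq n$, and that $n$ exceeds a large absolute constant. We do not optimize constants.

\paragraph{Clusterings and Network Decompositions:} We use the following two notions. In both, each node has to know its cluster and its parent in each tree that contains it.

\begin{definition}[Clustering]
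An \emph{$r$-separated clustering of radius $R$} is a collection of node sets, called clusters, at pairwise distance more than $r$ in $G$. Each cluster $C$ comes with a rooted spanning tree of $G[C]$ of depth at most $R$. A node is \emph{covered} if it lies in a cluster.
\end{definition}

\begin{definition}[Network Decomposition]
A \emph{decomposition with $k$ colors, diameter $R$ and congestion $1$} is a partition of $V$ into clusters, each with one of $k$ colors and with a tree in $G$ of diameter at most $R$ that contains the cluster. Clusters of the same color must be non-adjacent and must have node-disjoint trees. The decomposition is \emph{$r$-separated} if clusters of the same color are at distance more than $r$. It has \emph{strong} diameter $R$ if each tree consists of nodes of its own cluster only.
\end{definition}

\paragraph{Source Detection:} The following is the only result that we use without proof.

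\begin{lemma}[Lenzen and Peleg~\cite{LP13}]\label{lem:LP}
Suppose that some nodes of an unweighted graph are sources with distinct $O(\log n)$-bit names, and that all nodes know two integers $D$ and $K$. There is a deterministic $O(D+K)$-round \CONGEST algorithm in which each node $u$ learns the $K$ lexicographically smallest pairs $(d(u,s),\text{name of }s)$ among the sources $s$ with $d(u,s)\leq D$, or all of these pairs if there are fewer than $K$.
\end{lemma}

\section{Replacing Random Head Starts by a Deterministic Process}\label{sec:process}

In this section we prove the following theorem.

\begin{theorem}\label{thm:family}
Let $r\geq1$ be an integer and let $0<\eps\leq1/2$. There is a deterministic \CONGEST algorithm that, in $O(r\log^2 n/\eps^4)$ rounds, computes $T=\Theta(\log n/\eps^2)$ clusterings, each $r$-separated and of radius $O(r\log n/\eps)$, such that every node is covered by at least $(1-\eps)T$ of them.
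\end{theorem}

Section~\ref{sec:lists} describes the process and how it communicates. Section~\ref{sec:step} shows how to choose the head starts that are raised so that a potential function stays small. Section~\ref{sec:finish} derives the theorem from this. The algorithm runs separately in each connected component, so we assume that $G$ is connected.

\subsection{The Process}\label{sec:lists}

\paragraph{Parameters:} Let $L$ be the largest power of two with $2^{13L}\leq\log n$. Then $13L\leq\log\log n<26L$. Let $T$ be the smallest power of two with $T\geq10^5\ln n/\eps^2$. Then $L$ divides $T$, and $T\leq n^3$. For use in Theorem~\ref{thm:faster}, \emph{the process and all lemmas of this section also allow the value $r=1/L$}, in addition to positive integers $r$. Define the integers
\[
K=2^{3L+1}\qquad\text{and}\qquad D=r(T+3L).
\]
They satisfy
\begin{equation}\label{eq:bandwidth}
2^{8L}K\leq2^{12L}\leq\frac{\log n}{L}\leq D .
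\end{equation}

\paragraph{Construction:} Every node $c$ also acts as a \emph{center}. It has an integer \emph{head start} $h(c)$, which is initially $0$. The \emph{score} and the \emph{mass} of $c$ at a node $u$ are
\[
f(u,c)=r\,h(c)-d(u,c)\qquad\text{and}\qquad a(u,c)=2^{\lfloor f(u,c)/r\rfloor}=2^{\,h(c)-\lceil d(u,c)/r\rceil}.
\]
Node $u$ ranks the centers by decreasing score, with ties broken in favor of the smaller identifier. A center $c$ is \emph{eligible} for $u$ if $f(u,c)>-3rL-1$.

The process has $T$ \emph{steps}, which are grouped into \emph{phases} of $L$ consecutive steps. Before each phase, every node $u$ computes its \emph{list} $S_u$. It consists of the $K$ highest-ranked centers that are eligible for $u$, or of all eligible centers if there are fewer. The list stays fixed during the phase, while scores and masses always refer to the current head starts. Let
\[
Z_u=\sum_{c\in S_u}a(u,c),\qquad p_u(c)=\frac{a(u,c)}{Z_u}\ \text{ for }c\in S_u,\qquad p_u(c)=0\ \text{ for }c\notin S_u .
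\]
Node $u$ is \emph{settled} in a step, with \emph{leader} $c$, if $p_u(c)>2/3$ at the beginning of that step. If there is no such $c$, then $u$ is \emph{unsettled}. The step itself chooses a vector $x\in\{0,1\}^V$ and increases each $h(c)$ by $x_c$. The next two lemmas hold for any choice of these vectors.

\begin{lemma}\label{lem:lists}
The following hold for every node $u$.
\begin{itemize}
\item[(a)] $Z_u\geq1$, and neither a step nor a recomputation of the list decreases $Z_u$.
\item[(b)] At the beginning of each step, every $c\notin S_u$ has $a(u,c)\leq4^{-L-1}Z_u$.
\item[(c)] Suppose that $u$ is settled in a step with leader $c$, and let $v$ be any node on a shortest path from $u$ to $c$. Then, at the beginning of that step, $f(v,c)>f(v,c')+r$ for all $c'\neq c$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $f(u,u)\geq0$, the highest-ranked center is eligible and has mass at least $1$. Scores never decrease, so a step does not decrease $Z_u$, and eligible centers remain eligible. A new list has the largest total mass among all sets of at most $K$ eligible centers, and the old list is one such set.

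(b) Consider the moment at which the list is computed. If $c$ is eligible, then $K$ list members have mass at least $a(u,c)$, and so $a(u,c)\leq Z_u/K$. If $c$ is not eligible, then $f(u,c)/r<-3L$, and so $a(u,c)\leq2^{-3L-1}\leq Z_u/K$. By the beginning of any step of the phase, $a(u,c)$ has doubled at most $L-1$ times, and $Z_u$ has not decreased. The claim follows because $2^{L-1}/K=4^{-L-1}$.

(c) We have $a(u,c)>2Z_u/3$. Every $c'\neq c$ has $a(u,c')<Z_u/3$, where we use (b) if $c'\notin S_u$. Masses are powers of two, so $a(u,c)\geq4a(u,c')$. Hence $f(u,c)/r\geq\lfloor f(u,c')/r\rfloor+2>f(u,c')/r+1$, which is the claim for $v=u$. Moving from $u$ to $v$ increases the score of $c$ by exactly $d(u,v)$, and the score of $c'$ by at most $d(u,v)$.
\end{proof}

\paragraph{Communication:} Let $V_c=\{u: c\in S_u\}$. In an \emph{exchange}, all centers $c$ do the following at the same time. First, $c$ sends an $O(\log n)$-bit message to all of $V_c$. Then each $u\in V_c$ supplies a vector for $c$. These vectors have a common length of at most $2^{8L}$ and real entries in $[-n^2,n^2]$. The center $c$ learns their sum, with error at most $n^{-8}$ in each coordinate.

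\begin{lemma}\label{lem:exchange}
In $O(D)$ rounds of \CONGEST, the nodes can compute their lists with the corresponding scores and, for each nonempty $V_c$, a tree with node set $V_c$. This tree is rooted at $c$, has depth at most $D$, and its paths to the root are shortest paths of $G$. After that, an exchange takes $O(D)$ rounds. If the supplied entries are integers, then each node also learns the exact sum over its subtree.
\end{lemma}
\begin{proof}
\emph{Lists.} Each center $c$ simulates a path of $\lfloor r(T-h(c))\rfloor$ additional edges attached to itself, with a source at the far end. The name of this source is the fractional part of $r(T-h(c))$, which is a multiple of $1/L$, followed by the identifier of $c$. The distance from $u$ to the source is $\lfloor rT-f(u,c)\rfloor$. It is at most $D$ exactly if $c$ is eligible for $u$. Moreover, the pair of distance and name determines $f(u,c)$, and the lexicographic order of these pairs is the ranking of $u$. So Lemma~\ref{lem:LP} computes the lists in $O(D+K)=O(D)$ rounds. We also see that $d(u,c)\leq D$ for all $c\in S_u$.

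\emph{Trees.} Let $u\in V_c\setminus\{c\}$, and let $v$ be a neighbor of $u$ that is closer to $c$. Then $f(v,c)=f(u,c)+1$, so $c$ is eligible for $v$. Every center $c'$ has $f(u,c')\geq f(v,c')-1$. Hence, if $c'$ outranks $c$ at $v$, then it also outranks $c$ at $u$, and it is eligible for $u$. There are fewer than $K$ such centers, so $v\in V_c$. In $O(K)$ rounds, neighbors tell each other their lists and scores. Each $u\in V_c\setminus\{c\}$ then picks and informs a parent $v\in V_c$ with $f(v,c)=f(u,c)+1$.

\emph{Exchanges.} Each edge lies in at most $K\leq\log n$ trees, and both endpoints know which. We give each of these trees $B=\lfloor\log n/K\rfloor$ bits per round on the edge. The message of $c$ is pipelined down the tree in $O(D+K)$ rounds.

For the sums, round each entry to a multiple of $2^{-\lceil9\log n\rceil}$. This does not change integers, and it changes each sum by at most $n^{-8}$. Scale the entries to integers, and treat positive and negative parts separately. Each node concatenates its entries into one integer, with $O(\log n)$ bits per entry so that no sum overflows into the next entry. It remains to add these long integers. By~\eqref{eq:bandwidth}, they and their sums have $O(2^{8L}K)=O(D)$ digits in base $2^B$. A node at depth $j$ sends the $k$-th least significant digit of its subtree sum in round $D-j+k$. It can do so because its children sent their $k$-th digits one round earlier and it keeps the carry. This takes $O(D)$ rounds.
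\end{proof}

\subsection{Choosing Which Head Starts to Raise}\label{sec:step}

\paragraph{Potential:} Let
\[
\gamma=\frac{\eps}{60},\qquad\theta=1+\frac{\gamma}{200},\qquad\rho=\frac{1+2^{\gamma}}{2},\qquad\sigma=\frac{1+2^{-\gamma}}{2}.
\]
Suppose that $i$ steps have been completed, and let $N_u$ be the number of these steps in which $u$ was unsettled. We define
\[
\psi_c=\frac{2^{\gamma h(c)}}{\rho^{\,i}},\qquad\varphi_u=\frac{\theta^{N_u}Z_u^{-\gamma}}{\sigma^{\,i}},\qquad\Phi=\sum_{c\in V}\psi_c+\sum_{u\in V}\varphi_u .
\]
The terms $\psi_c$ keep the head starts from growing too fast. The terms $\varphi_u$ force $Z_u$ to grow, and to grow faster when $u$ is unsettled. The \emph{weight} of an unordered pair of distinct centers is
\[
w(c,c')=\sum_{u\in V}\varphi_u\,p_u(c)\,p_u(c'),
\]
and $W$ denotes the total weight of all pairs. A \emph{$b$-bit labeling} is a map $\chi:V\to\{0,1\}^b$, where each center knows its own label. A pair \emph{collides} if its two centers have the same label. We call a labeling \emph{good} if it has $16$ bits and the colliding pairs have total weight at most $W/2+n^{-5}$.

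We first show that a good labeling is all that a step needs. Then we show how to maintain one.

\begin{lemma}\label{lem:step}
Suppose that at the beginning of a step, $\Phi\leq3n$ and a good labeling $\chi$ is given. With $O(1)$ exchanges, we can choose $x$ such that the step increases $\Phi$ by at most $n^{-4}$.
\end{lemma}
\begin{proof}
We bound the new potential by a multilinear function $F(x)$, evaluate $F$ at the point where all $x_c=1/2$, and then round this point.

\paragraph{A Multilinear Upper Bound:} For $y\in[0,1]$ we have
\begin{equation}\label{eq:convex}
(1+y)^{-\gamma}\leq1-(1-2^{-\gamma})\,y-\frac{\gamma}{8}\,y(1-y).
\end{equation}
Indeed, the second derivative of $(1+y)^{-\gamma}+\frac{\gamma}{8}y(1-y)$ on $[0,1]$ is at least $\frac{\gamma}{4}\big((1+\gamma)2^{-\gamma}-1\big)$. This is nonnegative, since $2^\gamma\leq1+\gamma$ for $\gamma\in[0,1]$. So the function is convex and lies below its chord.

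Let $y_u=\sum_c p_u(c)x_c$. Let $\widetilde\varphi_u=\theta\varphi_u$ if $u$ is unsettled in this step, and $\widetilde\varphi_u=\varphi_u$ otherwise. For $x\in\{0,1\}^V$, the step multiplies $Z_u$ by $1+y_u$. It thus turns $\varphi_u$ into $\widetilde\varphi_u(1+y_u)^{-\gamma}/\sigma$, and it turns $\psi_c$ into $\psi_c(1+(2^\gamma-1)x_c)/\rho$. For such $x$ we also have $y_u(1-y_u)=\sum_{c\neq c'}p_u(c)p_u(c')x_c(1-x_{c'})$, and therefore
\[
\sum_u\varphi_u\,y_u(1-y_u)=\sum_{\{c,c'\}}w(c,c')\,(x_c+x_{c'}-2x_cx_{c'}).
\]
All terms on the right are nonnegative. We apply~\eqref{eq:convex}, use $\widetilde\varphi_u/\sigma\geq\varphi_u$ in its last term, and drop the colliding pairs. This shows that for $x\in\{0,1\}^V$, the new potential is at most
\begin{align*}
F(x)={}&\sum_c\psi_c\,\frac{1+(2^\gamma-1)x_c}{\rho}+\sum_u\widetilde\varphi_u\,\frac{1-(1-2^{-\gamma})y_u}{\sigma}\\
&-\frac{\gamma}{8}\sum_{\{c,c'\}:\,\chi(c)\neq\chi(c')}w(c,c')\,(x_c+x_{c'}-2x_cx_{c'}).
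\end{align*}

\paragraph{The Fractional Point:} If $u$ is unsettled, then $\sum_cp_u(c)^2\leq\max_cp_u(c)\leq2/3$, and so $\sum_{\{c,c'\}}p_u(c)p_u(c')\geq1/6$. Hence the values $\varphi_u$ of the unsettled nodes sum to at most $6W$. If all $x_c$ equal $1/2$, then so do all $y_u$, and both fractions in the first line of $F$ equal $1$. Since $\chi$ is good,
\[
F(\tfrac12,\dots,\tfrac12)\leq\Phi+\frac{\gamma}{200}\cdot6W-\frac{\gamma}{16}\Big(\frac W2-n^{-5}\Big)\leq\Phi+n^{-5}.
\]

\paragraph{Rounding:} We start from this point and go through the $2^{16}$ labels one by one. No monomial of $F$ contains two variables with the same label. So, with all other variables fixed, $F$ is an affine function of the variables that have the current label. The coefficient of $x_c$ is
\[
\psi_c\frac{2^\gamma-1}{\rho}-\sum_{u\in V_c}p_u(c)\Bigg(\widetilde\varphi_u\frac{1-2^{-\gamma}}{\sigma}+\frac{\gamma}{8}\,\varphi_u\sum_{c'\in S_u:\,\chi(c')\neq\chi(c)}p_u(c')(1-2x_{c'})\Bigg).
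\]
Once the centers have announced their labels and their current values of $x$, each node $u$ knows its summand. The summand has absolute value $O(\varphi_u)=O(n)$. So one exchange gives $c$ an estimate of its coefficient with error at most $n^{-8}$. Each center with the current label sets $x_c=1$ if its estimate is negative, and $x_c=0$ otherwise. This increases $F$ by at most $n^{-8}$ per center. At the end, $x\in\{0,1\}^V$ and $F(x)\leq\Phi+n^{-5}+n^{-7}\leq\Phi+n^{-4}$. A last exchange announces $x$, so that all nodes can update the scores in their lists.
\end{proof}

\begin{lemma}\label{lem:labels}
With $O(L)$ exchanges per phase, we can provide a good labeling at the beginning of each step, as long as $\Phi\leq3n$ has held up to that time.
\end{lemma}
\begin{proof}
We get from the identifiers to $16$ bits by repeatedly halving the label length. Halving a long label creates so few collisions that the result remains useful for many steps.

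\paragraph{One Halving:} Let $\chi$ be a $b$-bit labeling, where $b\geq32$ is a power of two. Let $m$ be a positive integer with $m\leq\min\{L,b/32\}$. A \emph{halving of strength $m$} works as follows. Read $\chi(c)$ as a polynomial $P_c$ of degree at most $3$ over the field with $2^{b/4}$ elements. Fix a set of $2^{8m}$ field elements, the same for all centers. For each $z$ in this set, let
\[
J_c(z)=\sum_{c':\ \chi(c')\neq\chi(c),\ P_{c'}(z)=P_c(z)}w(c,c').
\]
By the definition of $w$, this is a sum of one term for each $u\in V_c$. The term lies in $[0,\varphi_u]$, and $u$ can compute it from the labels of its list members. So one exchange gives $c$ estimates of all the values $J_c(z)$. It picks an element $z_c$ with the smallest estimate and takes the $(b/2)$-bit label $(z_c,P_c(z_c))$.

Distinct polynomials of degree at most $3$ agree in at most $3$ points. Averaging over $z$ thus gives $J_c(z_c)\leq3\cdot2^{-8m}\sum_{c'\neq c}w(c,c')+2n^{-8}$. We say that the halving \emph{loses} a pair if the pair collides under the new labeling but not under $\chi$. A lost pair $\{c,c'\}$ is counted in both $J_c(z_c)$ and $J_{c'}(z_{c'})$. So the lost pairs have total weight at most $3\cdot2^{-8m}W+n^{-6}$.

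\paragraph{How the Weights Change:} One step multiplies each $p_u(c)$ by $2^{x_c}/(1+y_u)\in[\frac12,2]$. It multiplies each $\varphi_u$ by a factor in $[2^{-\gamma},\theta2^{\gamma}]\subseteq[\frac12,2]$. Within a phase, each pair weight, and hence also $W$, therefore changes by a factor in $[\frac18,8]$ per step. Consider a halving of strength $m$ that was done at most $m-1$ steps ago, in the current phase. In terms of the \emph{current} weights, the pairs that it lost have total weight at most
\begin{equation}\label{eq:aging}
64^{m-1}\cdot3\cdot2^{-8m}\,W+8^{m-1}n^{-6}\leq\frac{3}{64}\,4^{-m}\,W+8^Ln^{-6}.
\end{equation}

\paragraph{Schedule:} We maintain labelings $\chi_1,\chi_2,\chi_4,\dots,\chi_{2L}$, where $\chi_m$ has $16m$ bits. At the start of a phase, once the lists are known, we write the identifiers with $b_0$ bits, where $b_0$ is the smallest power of two that is at least $\log n$. Note that $32L\leq b_0<2\log n$. We apply halvings of strength $L$ until $32L$ bits are left, and we call the result $\chi_{2L}$. This takes at most $\log\log n<26L$ halvings.

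Number the steps of the phase $j=0,\dots,L-1$. At the beginning of step $j$, we go through the powers of two $m\leq L$ that divide $j$, in decreasing order. (For $j=0$ these are all of $L,L/2,\dots,1$.) For each of them, we recompute $\chi_m$ from $\chi_{2m}$ by a halving of strength $m$. This takes $\sum_mL/m<2L$ further halvings per phase.

\paragraph{Correctness:} Whenever $\chi_{2m}$ is recomputed, so is $\chi_m$. In every step, the current $\chi_1$ therefore arises from the identifiers through a chain of halvings. The chain consists of the initial halvings, which are at most $L-1$ steps old, and of one halving of each strength $m=L,L/2,\dots,1$, which is at most $m-1$ steps old. It has length at most $27L$. Identifiers do not collide, so every pair that collides under $\chi_1$ was lost by some halving in the chain. By~\eqref{eq:aging}, these pairs have total weight at most
\[
\frac{3}{64}\Big(26L\cdot4^{-L}+\sum_{m\geq1}4^{-m}\Big)W+27L\cdot8^Ln^{-6}\leq\frac{3}{64}\Big(\frac{26}{4}+\frac13\Big)W+n^{-5}\leq\frac W2+n^{-5}.
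\]
So $\chi_1$ is good.
\end{proof}

\subsection{Every Node Is Settled in Most Steps}\label{sec:finish}

\begin{lemma}\label{lem:settled}
Run the process with the labelings of Lemma~\ref{lem:labels} and the steps of Lemma~\ref{lem:step}. This takes $O(TD)=O(r\log^2n/\eps^4)$ rounds of \CONGEST. Every node is unsettled in at most $\eps T$ steps, and a settled node is always within distance $O(r\log n/\eps)$ of its leader.
\end{lemma}
\begin{proof}
Each of the $T/L$ phases consists of one computation of the lists and of $O(L)$ exchanges. The round complexity thus follows from Lemma~\ref{lem:exchange}.

By Lemma~\ref{lem:lists}(a), we have $\Phi\leq2n$ before the first step, and recomputing the lists does not increase $\Phi$. By induction, using Lemmas~\ref{lem:step} and~\ref{lem:labels}, we have $\Phi\leq2n+i\,n^{-4}\leq3n$ after any number $i\leq T$ of steps. In particular, $\varphi_u\psi_c\leq9n^2$ for all $u$ and $c$ at all times. Since $\cosh t\leq e^{t^2/2}$, we have $\rho\sigma=\cosh^2(\frac{\gamma\ln2}{2})\leq e^{\gamma^2/8}$. Hence, at all times,
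\begin{equation}\label{eq:product}
\theta^{N_u}\Big(\frac{2^{h(c)}}{Z_u}\Big)^{\gamma}\leq9n^2e^{\gamma^2T/8}\qquad\text{for all }u,c\in V.
\end{equation}

Apply~\eqref{eq:product} after the last step, to a center $c$ with the largest head start. Then $Z_u\leq K2^{h(c)}$, and so $\theta^{N_u}\leq n^3e^{\gamma^2T/8}$. Using $\ln\theta\geq\gamma/201$ and $T\geq10^5\ln n/\eps^2$, we get
\[
N_u\leq\frac{201}{\gamma}\Big(3\ln n+\frac{\gamma^2T}{8}\Big)=\frac{36180\ln n}{\eps}+\frac{201}{480}\,\eps T\leq\eps T.
\]

Now apply~\eqref{eq:product} at the beginning of a step in which $u$ is settled, to its leader $c$. Then $Z_u<\frac32a(u,c)\leq\frac32\cdot2^{h(c)-d(u,c)/r}$, and so $2^{\gamma d(u,c)/r}\leq14n^2e^{\gamma^2T/8}$. Since $\gamma^2T=O(\log n)$, this gives $d(u,c)=O(r\log n/\eps)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:family}}]
Each step $i$ defines one clustering. For a center $c$, take all nodes that are settled in step $i$ with leader $c$, and let $C_{i,c}$ be the union of their paths to $c$ in the tree of $V_c$. A node belongs to $C_{i,c}$ exactly if its subtree contains such a node. So one additional exchange per step computes all these sets.

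By Lemma~\ref{lem:settled}, each nonempty $C_{i,c}$ is spanned by a tree of depth $O(r\log n/\eps)$, and every node is covered in at least $(1-\eps)T$ steps. It remains to check the separation. Let $v\in C_{i,c}$ and $v'\in C_{i,c'}$ with $c\neq c'$. By Lemma~\ref{lem:lists}(c),
\begin{align*}
2r&<\big(f(v,c)-f(v,c')\big)+\big(f(v',c')-f(v',c)\big)\\
&=\big(d(v',c)-d(v,c)\big)+\big(d(v,c')-d(v',c')\big)\leq2d(v,v').\qedhere
\end{align*}
\end{proof}

\section{Time vs.\ Decomposition Quality Trade-Offs}

We now turn the clusterings into network decompositions. We begin with the main result.

\begin{theorem}\label{thm:main}
There is a deterministic \CONGEST algorithm that computes a network decomposition with $O(\log n)$ colors, diameter $O(\log n)$ and congestion $1$ in $O(\log^2n)$ rounds. More generally, for every integer $r\geq1$, it computes an $r$-separated decomposition with $O(\log n)$ colors, diameter $O(r\log n)$ and congestion $1$ in $O(r\log^2n)$ rounds.
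\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:family} with $\eps=1/2$. Each node takes as its color the first index $i$ for which clustering $i$ covers it. For each cluster $C$ of clustering $i$, the nodes of color $i$ in $C$, if there are any, form a cluster of the decomposition. Its tree is the spanning tree of $C$. The trees of one color are at pairwise distance more than $r$, which gives both the separation and the congestion.
\end{proof}

The derandomization method of~\cite{GKM17,GHK18} now has the following cost. The best previous overhead was $\tO(\log^2n)$~\cite{GG24}. We recall the short argument.

\begin{corollary}\label{cor:derand}
Let $1\leq t\leq n$. Suppose that the solutions of a graph problem can be checked by a deterministic $t$-round \LOCAL algorithm, in the sense that all nodes accept exactly if the solution is valid. If the problem has a randomized $t$-round \LOCAL algorithm with error probability less than $1/n$, then it has a deterministic $O(t\log^2n)$-round \LOCAL algorithm.
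\end{corollary}
\begin{proof}
Consider running the randomized algorithm and then the checker. The expected number of rejecting nodes is less than $1$, and the verdict of a node depends only on the random strings within distance $2t$. Compute a $4t$-separated decomposition by Theorem~\ref{thm:main} and process its colors in order. Each cluster of the current color gathers its $O(t)$-hop neighborhood, in $O(t\log n)$ rounds. It then fixes the random strings of its nodes so that the conditional expectation of the number of rejecting nodes within distance $2t$ of it does not increase. No verdict depends on two clusters of the same color. So the total conditional expectation stays below $1$, and no node rejects once all strings are fixed.
\end{proof}

We next consider strong diameter. In the \LOCAL model, it suffices to run a weighted form of sequential ball growing~\cite{AP90,LS93} inside the clusters.

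\begin{theorem}\label{thm:local}
There is a deterministic \LOCAL algorithm that computes a network decomposition with $O(\log n)$ colors and strong diameter $O(\log n)$ in $O(\log^2n)$ rounds.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:family} with $r=1$ and $\eps=1/2$. Initially, every node is uncolored and has weight $\omega(v)=1$. We process the $T$ clusterings in order, each in $O(\log n)$ rounds. In clustering $i$, each cluster gathers the subgraph $H$ induced by its uncolored nodes, and it repeats the following until $H$ is empty. Pick a node of $H$, and let $B_j$ be the ball of radius $j$ around it in $H$. Take the smallest $j\geq0$ with $\omega(B_{j+1})\leq2\omega(B_j)$. Make $B_j$ a cluster of color $i$, double the weight of each node in $B_{j+1}\setminus B_j$, and delete $B_{j+1}$ from $H$.

Clusters of color $i$ are non-adjacent by construction. Each repetition removes weight $\omega(B_j)$ from the uncolored nodes and adds at most that much. So the uncolored nodes always have total weight at most $n$. The choice of $j$ gives $\omega(B_j)\geq2^j$, and hence $j\leq\log n$. Finally, a node that is never colored has its weight doubled in each clustering that covers it. That would be at least $T/2>\log n$ doublings, which is impossible.
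\end{proof}

In \CONGEST, a cluster cannot gather its topology. We instead apply Theorem~\ref{thm:family} twice. The first application creates groups of nodes that can coordinate, and each group then selects the best of the clusterings from the second application. This answers both questions of Chang and Ghaffari~\cite{CG21}.

\begin{theorem}\label{thm:strong}
For $0<\eps\leq1/2$, there is a deterministic $O(\log^2n/\eps^8)$-round \CONGEST algorithm that computes a $1$-separated clustering of radius $O(\log n/\eps)$ covering at least $(1-\eps)|V|$ nodes. Consequently, a network decomposition with $O(\log n)$ colors and strong diameter $O(\log n)$ can be computed deterministically in $O(\log^3n)$ rounds of \CONGEST.
\end{theorem}
\begin{proof}
The second claim follows from the first: we apply it $\lfloor\log n\rfloor+1$ times with $\eps=1/2$, each time to the subgraph induced by the nodes that are not yet covered. We now prove the first claim.

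\paragraph{Forming Groups:} Apply Theorem~\ref{thm:family} with $r=2$ and with $\delta=\eps^2/20$ in place of $\eps$. Let $U=V$, and process the $T$ clusterings in order. For each cluster $C$ of the current clustering, let $X=C\cap U$, and let $Y$ be the set of nodes of $U\setminus C$ that have a neighbor in $C$. Since the clustering is $2$-separated, the sets $Y$ of its clusters are disjoint and consist of uncovered nodes. Each node of $Y$ reports to one neighbor in $C$, and the cluster counts $X$ and $Y$ along its tree. If $X\neq\emptyset$ and $|Y|\leq\frac\eps4|X|$, then $X$ becomes a \emph{group}, the nodes of $Y$ are \emph{discarded}, and both sets are removed from $U$.

Groups from the same clustering are non-adjacent, and a new group leaves no neighbor in $U$. So all groups are pairwise non-adjacent. At most $\frac\eps4|V|$ nodes are discarded. By averaging, some clustering leaves at most $\delta|V|$ nodes uncovered. A node that is still in $U$ after this clustering has been processed is either uncovered or lies in a set $X$ with $|X|<\frac4\eps|Y|$. There are at most $(1+\frac4\eps)\delta|V|\leq\frac\eps4|V|$ such nodes. Hence the groups contain at least $(1-\frac\eps2)|V|$ nodes.

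\paragraph{Selecting Clusters:} Apply Theorem~\ref{thm:family} to the subgraph induced by the union of the groups, with $r=1$ and with $\eps/2$ in place of $\eps$. This gives $T'=O(\log n/\eps^2)$ clusterings of radius $O(\log n/\eps)$. Each of their clusters is connected and thus lies inside one group. Every group selects the clustering that covers the most of its nodes, and it outputs those clusters of this clustering that it contains. By averaging, they cover at least a $1-\frac\eps2$ fraction of the group. The output clusters are pairwise non-adjacent and cover at least $(1-\frac\eps2)^2|V|\geq(1-\eps)|V|$ nodes.

\paragraph{Round Complexity:} A group makes its selection by pipelining $T'$ counts along the tree of the cluster $C$ from which it was formed. Groups that come from the same clustering have disjoint trees and do this in parallel. Forming the groups and selecting therefore take $O(T\cdot(\log n/\delta+T'))=O(\log^2n/\delta^3)$ rounds. The total is dominated by the $O(\log^2n/\delta^4)$ rounds of the first application of Theorem~\ref{thm:family}.
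\end{proof}

Lastly, we trade colors for speed. With $r=1/L$, the trees are shallower and each step is faster by a factor of $\Theta(\log\log n)$. Adjacent settled nodes may then have different leaders, but we can separate them with few additional colors, using the polynomial technique of Linial~\cite{Lin92}.

\begin{theorem}\label{thm:faster}
There is a deterministic \CONGEST algorithm that computes a network decomposition with $O(\log^4n)$ colors, diameter $O(\log n/\log\log n)$ and congestion $1$ in $O(\log^2n/\log\log n)$ rounds.
\end{theorem}
\begin{proof}
Run the process of Section~\ref{sec:process} with $r=1/L$ and $\eps=1/2$, and compute the sets $C_{i,c}$ as in the proof of Theorem~\ref{thm:family}. We have $D=O(\log n/\log\log n)$. By Lemma~\ref{lem:settled}, this takes $O(\log^2n/\log\log n)$ rounds, and every node is settled in some step.

Fix a finite field whose size $q$ satisfies $K\log n<q\leq2K\log n$. Let $Q_c$ be the polynomial over this field whose coefficients are the binary digits of the identifier of $c$. Two such polynomials agree in at most $\log n$ points. Consider a node $u$, the first step $i$ in which it is settled, and its leader $c$ and list $S_u$ in that step. Node $u$ picks a field element $z$ with $Q_c(z)\neq Q_{c'}(z)$ for all $c'\in S_u\setminus\{c\}$, and it takes the color $(i,z,Q_c(z))$. Since $K^2\leq\log n$, there are at most $Tq^2=O(\log^4n)$ colors.

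The nodes with the same color and the same leader $c$ form a cluster. Its tree is the spanning tree of $C_{i,c}$, which has depth at most $D$. By Lemma~\ref{lem:lists}(c), $c$ is the unique center with the largest score at every node of $C_{i,c}$ at the beginning of step $i$. So the trees of one color are disjoint.

Finally, suppose that adjacent nodes $u$ and $v$ have the same color $(i,z,\cdot)$ but different leaders $c$ and $c'$. Consider the beginning of step $i$. Since $r=1/L$, the mass of a center changes by a factor of at most $2^L$ across an edge. Also, $a(v,c')\geq a(v,c)$ by Lemma~\ref{lem:lists}(c). Hence
\[
a(u,c')\geq2^{-L}a(v,c')\geq2^{-L}a(v,c)\geq4^{-L}a(u,c)>4^{-L-1}Z_u .
\]
By Lemma~\ref{lem:lists}(b), we get $c'\in S_u$. But then $Q_c(z)\neq Q_{c'}(z)$ by the choice that $u$ made, so the two colors differ. This contradiction shows that clusters of the same color are non-adjacent.
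\end{proof}

\paragraph{Remark:} Two gaps to randomized algorithms remain. For strong diameter in \CONGEST, Theorem~\ref{thm:strong} is slower than~\cite{EN16} by a factor of $\log n$. For weak diameter, a randomized \LOCAL algorithm can build all colors concurrently in $O(\log n)$ rounds, as noted in~\cite{GG24}. We do not know whether a deterministic algorithm can do the same. A faster construction alone would not improve Corollary~\ref{cor:derand}, where processing the colors already takes as long as computing the decomposition.

\end{document}
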